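\documentclass[10pt,final]{IEEEtran}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mincut}{\operatorname{mincut}}
\newcommand{\In}{\mathcal{I}}

\begin{document}
\title{The Excluded Grid Exponent Is Two:\\A Network Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every graph of large treewidth has a large grid minor, but the correct relation between the two parameters has been open since the work of Robertson and Seymour. To force a $g\times g$ grid, treewidth $\Omega(g^2\log g)$ is necessary. Chuzhoy and Tan showed that $g^9\log^{O(1)}g$ is sufficient.

We prove that treewidth $g^2\,2^{O(\sqrt{\log g\log\log g})}$ is sufficient. The optimal exponent is therefore $2$, and the conjecture that it is $3$ is false. We begin with the identity between min-cuts and ranks of a single system matrix, which comes from algebraic network coding. It yields a minor in which the size of every vertex set is at most nearly quadratic in its boundary. In this minor we find, at every scale, either a large crossbar or many small grids. At the scale where one outcome gives way to the other, the crossbar joins the small grids into a large one.
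\end{abstract}

\begin{IEEEkeywords}
Treewidth, Grid Minor, System Matrix, Min-cut, Disjoint Paths, Crossbar
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

Determining the treewidth that forces a given grid minor is a basic open problem of structural graph theory. Let $f(g)$ be the least integer such that every graph of treewidth at least $f(g)$ has the $g\times g$ grid as a minor. Robertson and Seymour \cite{gm5} proved that $f(g)$ is finite. Robertson, Seymour and Thomas \cite{rst} showed that $f(g)=\Omega(g^2\log g)$ and suggested that this may be the true order. Demaine, Hajiaghayi and Kawarabayashi \cite{dhk} conjectured instead that $f(g)=\Theta(g^3)$. The best upper bound known to us is $g^9\log^{O(1)}g$ \cite{ct}.

In this paper, we prove that
\begin{equation}\label{eq:main}
f(g)\le g^2\,2^{O(\sqrt{\log g\,\log\log g})}.
\end{equation}
Hence $f(g)=g^{2+o(1)}$, which settles the exponent and refutes the conjecture of \cite{dhk}. We do not determine the lower-order factor.

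Our starting point is an idea that Kim, Erez, Yeh and M\'edard \cite{keym} applied to deterministic wireless networks, following Koetter and M\'edard \cite{km}. If every link has a free coefficient, then a min-cut is a rank in the system matrix $(I-F)^{-1}$, and one matrix describes all connections at once. We apply this to a graph that is minimal subject to carrying two given connections. Minimality produces a triangular matrix, and the system matrix bounds its rank. As a result, a set behind a cut of order $b$ has $O(b^2)$ vertices. This bound limits the depth of our recursion. It also forces every long path to escape from every small cut.

The intuition for the rest is as follows; we ignore subpolynomial factors. Consider a graph of treewidth $\kappa$ and a scale $s$. A well-connected cluster with $s$ boundary edges either has a moderately large clique minor or has an $s\times s$ grid minor \cite{gstw}. Clusters of the first kind let paths cross. If traffic can avoid the second kind, we build a crossbar that routes $\kappa/s$ disjoint paths in any prescribed pattern. Otherwise, we obtain many $s\times s$ grids that are well connected to the rest of the graph. Unless one outcome already finishes the proof, both occur at neighboring scales. The crossbar can then join the sides of $\kappa/s^2$ small grids. Their total area is $\kappa$, whatever the value of $s$.

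Section \ref{sec:background} reviews earlier work and states the results that we use. Section \ref{sec:model} fixes the model, and Section \ref{sec:algebraic} contains the system matrix argument. Section \ref{sec:clusters} collects properties of clusters. Crossbars and small grids are attached to prescribed vertices in Section \ref{sec:attach}, and Section \ref{sec:recursion} shows that one of the two can always be found. Section \ref{sec:grid} constructs the grid, and Section \ref{sec:conclusions} concludes.

\section{Background}\label{sec:background}

The first polynomial bound on $f$ is due to Chekuri and Chuzhoy \cite{cc}, with exponent $98$. The exponent was reduced by Chuzhoy \cite{chuzhoy}, and then to $9$ in \cite{ct}. When a fixed clique minor is excluded, the relation is linear \cite{dh}. Reference \cite{gstw} made the dependence on the clique polynomial.

Several of our steps build on known ideas. The description of disjoint paths by determinants goes back to \cite{lindstrom}\cite{ip}, and \cite{kw} used rank arguments to count vertices that are essential for cuts. Our reduced network follows the construction of \cite{sparsifier}, which proves a quartic size bound for two connections. We replace that bound by a local quadratic one, although any polynomial local bound would serve in the later sections. A related quadratic count of branching vertices appears in \cite{xuhan}. Lemma \ref{lem:normal} adapts the rooted minor arguments of \cite{gm13}\cite{msw}. The use of well-linked clusters as routers is familiar from \cite{andrews}\cite{routing}. The passage from random paths to a minor by subdivision is taken from \cite{kl}.

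We use the following six results without proof. A pair $(A,B)$ of disjoint vertex sets is \emph{linked} if $|A|=|B|$ and there are $|A|$ vertex-disjoint paths from $A$ to $B$. Such a set of paths is a \emph{linkage}.

\begin{theorem}[Path of Sets \cite{cc}]\label{thm:pos}
There is a constant $c_0$ with the following property. For integers $\kappa,\ell,k\ge2$ with $k\ge\kappa(\ell\log_2 k)^{c_0}$, every graph of treewidth $k$ has a minor $G_1\cup\dots\cup G_\ell$ with disjoint $\kappa$-sets $A_1,\dots,A_{\ell+1}$ such that:
\begin{enumerate}
\item $G_i$ and $G_{i+1}$ share exactly the vertices of $A_{i+1}$, and non-consecutive $G_i$ are disjoint;
\item $(A_i,A_{i+1})$ is linked in $G_i$, and so is every pair of disjoint subsets of $A_i$ of equal size.
\end{enumerate}
\end{theorem}

This is a strong path-of-sets system with its connecting paths contracted.

\begin{theorem}[Cut-Matching Game \cite{krv}]\label{thm:krv}
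Let $|T|=\kappa$ be even. In each round, one player bisects $T$ and the other supplies a perfect matching across the bisection. The first player can ensure that, after $O(\log^2\kappa)$ rounds, the union of the matchings has edge expansion $\Omega(1)$.
\end{theorem}

\begin{theorem}[Excluded Clique \cite{gstw}]\label{thm:gstw}
There is a constant $c_1$ such that, for $h,g\ge2$, a graph with no $K_h$ minor and no $g\times g$ grid minor has treewidth at most $h^{c_1}g$.
\end{theorem}

\begin{theorem}[Flow-Cut Gap \cite{llr}]\label{thm:llr}
Consider pairwise demands in an $n$-vertex graph. If the demand across every cut is at most $\theta$ times its number of edges, then the demands can be routed fractionally with load $O(\theta\log n)$ on each edge.
\end{theorem}

\begin{theorem}[Important Cuts {\cite[Ch.~8]{book}}]\label{thm:important}
Fix vertices $v\ne t$, and consider the vertex sets that contain $v$, avoid $t$, and have at most $k$ leaving edges. One can choose at most $4^k$ of them so that every connected one is contained in a chosen one.
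\end{theorem}

\begin{theorem}[Local Lemma \cite{hss}]\label{thm:lll}
Consider finitely many bad events, determined by independent variables, with weights $x(B)\in[0,1)$. For an event $E$, let $w(E)=\prod(1-x(B))$, over the bad events $B\ne E$ that share a variable with $E$. If $\Pr[B]\le x(B)w(B)$ for every bad $B$, then with positive probability no bad event occurs. Conditioned on this, every event $E$ has probability at most $\Pr[E]/w(E)$.
\end{theorem}

\section{Network Model}\label{sec:model}

Graphs are finite and undirected. They may have parallel edges, but the minors that we seek are simple. The \emph{size} of a graph is its number of vertices plus its number of edges. We write $e(W,W')$ for the number of edges between disjoint sets $W$ and $W'$.

A \emph{separation} is a pair $(X,Y)$ of sets covering all vertices, with no edge between $X\setminus Y$ and $Y\setminus X$. Its \emph{separator} is $X\cap Y$, and its \emph{order} is $|X\cap Y|$. It is an $A$--$B$ separation if $A\subseteq X$ and $B\subseteq Y$. The least order of an $A$--$B$ separation is $\mincut(A,B)$. By Menger's theorem, this is the maximum number of disjoint $A$--$B$ paths. Recall that a vertex-weighted graph $G$ has a \emph{balanced} separation of order at most $\tw(G)+1$, in which neither $X\setminus Y$ nor $Y\setminus X$ has more than $2/3$ of the weight.

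A \emph{model} of $H$ consists of disjoint connected \emph{branch sets} $B_v$, $v\in V(H)$, with an edge between $B_u$ and $B_v$ for each $uv\in E(H)$. A minor is \emph{rooted} at $Z$ if the vertices of $Z$ lie in distinct branch sets. These vertices keep their names in the minor.

A \emph{network} is a graph $G=(V,E)$ with a set $T$ of $\kappa$ terminals, each of which has one extra dangling edge. Throughout, $\kappa$ is larger than a suitable absolute constant, and
\[
L=\lceil\log_2\kappa\rceil .
\]
The \emph{ports} of $S\subseteq V$ are the edges leaving $S$, including the dangling edges at $S\cap T$. Their number is $b(S)$, and their ends in $S$ are the \emph{port vertices}. For $W\subseteq S$, let $p_S(W)$ count the ports of $S$ whose end lies in $W$.

\begin{definition}[\textbf{Cluster}]
A nonempty set $S$ is a cluster if every partition $S=W\cup W'$ satisfies
\[
e(W,W')\ge L^{-3}\min\{p_S(W),p_S(W')\}.
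\]
\end{definition}

\begin{definition}[\textbf{Reduced network}]
A network is reduced if it has the following properties.
\begin{enumerate}
\item[R1)] $G$ has maximum degree at most $8$.
\item[R2)] $V$ is a cluster.
\item[R3)] $|S|\le L^3b(S)^2$ for every $S\subseteq V$.
\item[R4)] Every $G[S]$ has a path decomposition whose bags have at most $2b(S)$ vertices.
\end{enumerate}
\end{definition}

In a reduced network, $|V|$ and all values $b(S)$ are at most $\kappa^3$. Every nonempty set has a port by R3, so every cluster is connected.

\section{Algebraic Formulation}\label{sec:algebraic}

\subsection{System matrix $M$}

Consider a simple graph on vertex set $V$. For each ordered pair of adjacent vertices, let $F_{u,v}$ be a new indeterminate, and set the other entries of $F$ to zero. The \emph{system matrix} is $M=(I-F)^{-1}$, over the field of rational functions. We need the principle of \cite{keym} in the following form.

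\begin{theorem}[Min-cut as Rank]\label{thm:rank}
For all $A,B\subseteq V$, we have $\rank M[A,B]=\mincut(A,B)$.
\end{theorem}
\begin{IEEEproof}
Suppose that $|A|=|B|$. By Jacobi's identity, $M[A,B]$ is nonsingular exactly when $(I-F)[V\setminus B,V\setminus A]$ is. The nonzero terms of the latter determinant are distinct monomials. They correspond to bijections $V\setminus B\to V\setminus A$ that send each vertex to itself or to a neighbor. Iterating such a bijection from $A$ gives $|A|$ disjoint $A$--$B$ paths. Conversely, such paths define a bijection that fixes all other vertices. The theorem follows by considering all square submatrices.
\end{IEEEproof}

For a linked pair $(A,B)$, define
\begin{equation}\label{eq:schur}
M_{A,B}=M-M[V,B]\,M[A,B]^{-1}M[A,V].
\end{equation}
Each entry is a Schur complement. By Theorem \ref{thm:rank},
\begin{equation}\label{eq:zero}
M_{A,B}(x,y)\ne0\iff \mincut(A\cup\{x\},B\cup\{y\})>|A|.
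\end{equation}

\subsection{Minimal graphs for two connections}

Let $(A,B)$ and $(C,D)$ be linked in $G$, and put $Q=A\cup B\cup C\cup D$. We call $G$ \emph{minimal} if no proper minor rooted at $Q$ keeps both pairs linked. A minimal graph is simple and is the union of two linkages.

We use two observations about an edge with an end outside $Q$. If the edge lies on a linkage of a pair, then contracting it keeps that pair linked. If contracting it unlinks $(C,D)$, then by Menger's theorem both its ends lie in the separator of a $C$--$D$ separation of order $|C|$.

\begin{theorem}[Local Size Bound]\label{thm:size}
If $G$ is minimal, then every $S\subseteq V\setminus Q$ satisfies $|S|\le4\mincut(S,Q)^2$.
\end{theorem}
\begin{IEEEproof}
For each $v\in S$, choose an edge $e_v=u_vv$. Deleting it unlinks one pair, say $(A,B)$. Thus $G-e_v$ has an $A$--$B$ separation $(X_v,Y_v)$ of order $|A|-1$. After exchanging $A$ and $B$ if necessary, $u_v\in X_v\setminus Y_v$ and $v\in Y_v\setminus X_v$. Every linkage from $A$ to $B$ traverses $e_v$ from $u_v$ to $v$. Contracting $e_v$ must therefore unlink $(C,D)$. Hence there is a $C$--$D$ separation $(X'_v,Y'_v)$ of order $|C|$ with $u_v,v\in X'_v\cap Y'_v$.

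There are four possibilities for the ordered pair that plays the role of $(A,B)$. Let $S'$ consist of the vertices that share one of them. The edges $e_v$, $v\in S'$, are distinct, because the direction of traversal determines $v$.

We first order $S'$ so that
\begin{equation}\label{eq:order}
M_{A,B}(v,u_w)=0\quad\text{whenever $v$ precedes $w$.}
\end{equation}
Choose any $x\in S'$. Every other $e_v$ has both ends in $X_x$ or both ends in $Y_x$. Put $v$ before $x$ in the first case, and after $x$ otherwise. Both $(X_x,Y_x\cup\{u_x\})$ and $(X_x\cup\{x\},Y_x)$ are $A$--$B$ separations of $G$ of order $|A|$. By (\ref{eq:zero}), they give (\ref{eq:order}) for all pairs that involve $x$ or lie on opposite sides of $x$. Order the two sides recursively.

Now define two matrices indexed by $S'\times S'$:
\begin{align*}
N_1(v,w)&=M_{A,B}(v,u_w)-M_{C,D}(v,u_w),\\
N_2(v,w)&=M_{A,B}(v,u_w)-M_{D,C}(v,u_w).
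\end{align*}
By (\ref{eq:schur}), their columns lie in the column space of $M[S',Q]$. So each has rank at most $\mincut(S,Q)$, and their entrywise product $N$ has rank at most $\mincut(S,Q)^2$.

If $v\in X'_w$, then $M_{C,D}(v,u_w)=0$. If $v\in Y'_w$, then $M_{D,C}(v,u_w)=0$. Together with (\ref{eq:order}), this shows that $N(v,w)=0$ when $v$ precedes $w$. It also shows that $N(v,v)=M_{A,B}(v,u_v)^2$. This entry is nonzero, since removing $e_v$ from a linkage leaves $|A|+1$ disjoint paths from $A\cup\{v\}$ to $B\cup\{u_v\}$. Thus $N$ is triangular of rank $|S'|$, and the bound follows.
\end{IEEEproof}

\begin{example}
In the $k\times k$ grid, let $A,B$ be the first and last columns, and $C,D$ the first and last rows. This graph is minimal. Its $(k-2)^2$ interior vertices have min-cut less than $4k$ to $Q$, so the exponent in Theorem \ref{thm:size} is tight.
\end{example}

\begin{lemma}\label{lem:insep}
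If $G$ is minimal and $Q=A\cup B$, then every vertex lies in the separator of an $A$--$B$ separation of order $|A|$.
\end{lemma}
\begin{IEEEproof}
For vertices of $Q$, use $(A,V)$ or $(V,B)$. For $v\notin Q$, it suffices to find an edge at $v$ whose contraction unlinks $(A,B)$. Take any edge at $v$. If its contraction unlinks $(C,D)$ instead, then $v$ lies in a minimum $C$--$D$ separator, and hence on a linkage of $(C,D)$. An edge of this linkage at $v$ has the required property.
\end{IEEEproof}

\subsection{Construction of a reduced network}

\begin{theorem}[Reduction]\label{thm:reduce}
Every graph of sufficiently large treewidth $k$ has a minor that is a reduced network with $k/\log^{O(1)}k\le\kappa\le k$.
\end{theorem}
\begin{IEEEproof}
Apply Theorem \ref{thm:pos} with $\kappa$ even and with $\ell=O(L^2)$ the number of rounds in Theorem \ref{thm:krv}. Put $T=A_1$. We process $G_1,\dots,G_\ell$ in turn and build $\kappa$ disjoint \emph{horizontal paths} starting in $T$.

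Before round $i$, these paths identify $T$ with $A_i$, so the game specifies a bisection $(C_i,D_i)$ of $A_i$. Replace $G_i$ by a rooted minor that is minimal for $(A_i,A_{i+1})$ and $(C_i,D_i)$. A linkage of the first pair extends the horizontal paths. A linkage of the second supplies the matching for this round. Let $G$ be the union of the resulting graphs.

Each $G_i$ has maximum degree at most $4$, which gives R1. Each matching edge is represented by a walk along two horizontal paths and one $C_i$--$D_i$ path. Every edge of $G$ lies on at most $\ell+1$ of these walks. Since $\ell=O(L^2)$, expansion gives R2.

Let $S\subseteq V$ and $b=b(S)$. A horizontal path that meets $S$ starts in $S$ or enters it, so there are at most $b$ such paths. Hence $S$ has at most $2b$ vertices in $A_i\cup A_{i+1}$. A path in $G_i$ from $S$ to $A_i\cup A_{i+1}$ ends at one of these vertices or leaves $S$. The corresponding min-cut is therefore at most $3b$. Theorem \ref{thm:size} gives $|S|\le\ell(2b+36b^2)$, and R3 follows.

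Finally, consider the $A_1$--$A_{\ell+1}$ separations of order $\kappa$. By submodularity, they form a lattice, ordered by increasing first side and decreasing second side. By Lemma \ref{lem:insep}, every vertex lies in one of their separators. Take a maximal chain $(X_j,Y_j)$ in this lattice. The sets $X_{j+1}\cap Y_j$ form a path decomposition of $G$.

Suppose that a vertex of $X_{j+1}\cap Y_j$ lies in neither of the two corresponding separators. Choose $(X,Y)$ in the lattice with this vertex in its separator. Then
\[
\big((X\cup X_j)\cap X_{j+1},\ (Y\cap Y_j)\cup Y_{j+1}\big)
\]
lies strictly between two consecutive members of the chain, a contradiction. So each bag is the union of two separators. Each separator consists of one vertex from each horizontal path. Restricting the bags to $S$ gives R4.
\end{IEEEproof}

From now on, $G$ is a reduced network.

\section{Properties of Clusters}\label{sec:clusters}

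\begin{lemma}[Splitting]\label{lem:split}
Let $R,i\ge1$ be integers and $|S|\le R^i$. Then $S$ can be partitioned into clusters $U$ with $|U|\le R^{i-1}$ and $\sum_U b(U)\le66R\,b(S)$.
\end{lemma}
\begin{IEEEproof}
Order $S$ by first appearance in the decomposition of R4. The edges from an initial segment to the rest of $S$ all have an end in one bag, so there are at most $16b(S)$ of them. Cut the order into at most $R$ intervals of at most $R^{i-1}$ vertices. These have at most $33R\,b(S)$ ports in total.

Put $\eta=1/(3L)$. We show by induction on the number of vertices that a set with $b$ ports splits into clusters with at most $b^{1+\eta}\le2b$ ports in total. If the set is not a cluster, it has a partition whose sides hold $p\le p'$ of its ports and are joined by $e<p/L^3$ edges. Then $p+e\le0.6b$ and $p'+e\le b$. By induction, the total is at most
\[
b^\eta\big[(p+e)(1-\eta/4)+p'+e\big]\le b^{1+\eta},
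\]
because $0.6^\eta\le1-\eta/4$ and $2e\le\eta p/4$.
\end{IEEEproof}

\begin{lemma}[Flows]\label{lem:flows}
Let $U$ be a cluster with $b$ ports.
\begin{enumerate}
\item Any two $[0,1]$-weightings of the ports with equal sums can be joined by a flow in $G[U]$ with edge load at most $L^3$.
\item For each ordered pair of ports, there is a distribution on paths in $G[U]$ between their ends, with the following property. If the two ports are independent and uniform, then each vertex lies on the path with probability at most $L^5/b$.
\item $\tw(G[U])+1\ge b/L^4$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Consider a cut with $e$ edges and with $p\le p'$ ports on its sides. In 1), the net demand across it is at most $p\le L^3e$, so max-flow min-cut applies. In 2), the demand across it is $2pp'/b^2\le2L^3e/b$. Theorem \ref{thm:llr} gives edge load $O(L^4/b)$, and R1 gives the claim. For 3), put $w=\tw(G[U])+1$ and take a balanced separation $(X,Y)$ with respect to the ports. The cut $(X,Y\setminus X)$ gives $8w\ge L^{-3}(b/3-9w)$, which suffices.
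\end{IEEEproof}

We call the path in 2) the \emph{random path} of $U$. For an integer $j\ge1$, a \emph{$j$-pocket} of $U$ is a connected set $W\subseteq U$ with $e(W,U\setminus W)\le8j$ and $p_U(W)\le8jL^3$.

\begin{lemma}[Pockets]\label{lem:pockets}
Let $U$ be a cluster and $j\le b(U)/L^7$. There are at most $\kappa^3L^34^{16j}$ sets $W'\subseteq U$, each with $p_U(W')\le16jL^3$, such that every $j$-pocket lies in one of them.
\end{lemma}
\begin{IEEEproof}
Divide the ports into $L^3$ blocks, each with at least $jL^4$ ports. For each block, add a sink $t$ to $G[U]$ and make it the outer end of the ports in that block. For each block and each $v\in U$, take the sets given by Theorem \ref{thm:important} with $k=16j$.

A $j$-pocket holds at most $8j$ ports of some block, so it lies in one of these sets. For each such set $W'$, we have $e(W',U\setminus W')\le16j$ and $p_U(U\setminus W')\ge jL^4-16j>16jL^3$. Since $U$ is a cluster, $p_U(W')\le16jL^3$.
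\end{IEEEproof}

\section{Crossbars and Tiles}\label{sec:attach}

A minor is useful to us only if it can be reached from prescribed vertices. Paths from those vertices may cut through its branch sets. In this section, we show that the damage is small.

\subsection{Light separations}

For $z\ge1$, a graph $H$ is \emph{$z$-robust} if every separation of order at most $z$ has a side with fewer than $|V(H)|/4$ vertices. This forces $|V(H)|>4$.

Fix a model of a $z$-robust graph $H$ in $G[U]$, where $U$ is a cluster. A separation $(X,Y)$ of $G[U]$ is \emph{light} if more than $|V(H)|/2$ branch sets lie in $Y\setminus X$. The branch sets that meet $X$ and those that meet $Y$ define a separation of $H$ of no larger order. So if the order is at most $z$, one of $(X,Y)$ and $(Y,X)$ is light.

We call $(X,Y)$ \emph{tight for $W$} if it has minimum order among the light separations with $W\subseteq X$. In that case, with $Z=X\cap Y$,
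\begin{equation}\label{eq:link}
G[X]\text{ has $|Z|$ disjoint paths from $W$ to $Z$.}
\end{equation}
Indeed, a $W$--$Z$ separation $(X_1,X_2)$ of $G[X]$ gives a light separation $(X_1,X_2\cup Y)$ of the same order.

\begin{lemma}\label{lem:light}
If $(X,Y)$ is light and has order $k\le z/L^4$, then $b(Y\setminus X)\ge z/4$ and $p_U(X)\le\min\{8kL^3,\ b(U)/2\}$.
\end{lemma}
\begin{IEEEproof}
Let $\In$ index the branch sets in $Y\setminus X$. Its outer neighborhood $N_H(\In)$ has at most $k$ vertices, so robustness gives $|\In|>\frac34|V(H)|$. Suppose that $\tw(H[\In])<z-k$. Adding $N_H(\In)$ to the separator extends a balanced separation of $H[\In]$ to a separation of $H$ of order at most $z$. Both its sides have at least $|\In|/3$ vertices, contrary to robustness.

Hence $\tw(G[Y\setminus X])\ge z-k$, and R4 gives the first claim. At most $8k$ edges join $X$ to $Y\setminus X$, so $p_U(Y\setminus X)\ge z/4-8k>8kL^3$. The second claim follows because $U$ is a cluster.
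\end{IEEEproof}

\begin{lemma}[Normal Form]\label{lem:normal}
Let $(X,Y)$ be tight for some set, and let $Z=X\cap Y$ have at most $z$ vertices. There are a set $\In\subseteq V(H)$ with $|\In|>\frac34|V(H)|$, a map $\phi:Z\to V(H)\setminus\In$, and a minor $G'$ of $G[Y]$ rooted at $Z$, such that:
\begin{enumerate}
\item $V(G')=Z\cup\In$ and $G'[\In]=H[\In]$;
\item $N_H(\In)\subseteq\phi(Z)$, and the neighbors of each $x\in Z$ in $G'$ lie in $\In\cap N_H(\phi(x))$;
\item every separation $(X',Y')$ of $G'$ with $Z\subseteq X'$ and $|Y'\setminus X'|>|V(H)|/2$ has order at least $|Z|$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Consider minors $G'$ of $G[Y]$ rooted at $Z$, together with disjoint, possibly empty, sets $B_v\subseteq V(G')$ for $v\in V(H)$. Call $v$ \emph{inner} if $B_v$ is nonempty and avoids $Z$. Lightness now counts nonempty sets $B_v$. We require two conditions.
\begin{enumerate}
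\item[a)] If $v$ is inner, then $B_v$ is connected and has an edge to $B_u$ for every neighbor $u$ of $v$. Otherwise, every component of $B_v$ meets $Z$.
\item[b)] More than half of the vertices of $H$ are inner, and every light $(X',Y')$ with $Z\subseteq X'$ has order at least $|Z|$.
\end{enumerate}

These conditions hold for $G[Y]$ and the restricted branch sets. Indeed, a component of $B_v\cap Y$ that avoids $Z$ is a whole branch set in $Y\setminus X$. Also, a light separation $(X',Y')$ of $G[Y]$ with $Z\subseteq X'$ extends to a light separation $(X\cup X',Y')$ of the same order.

Choose $G'$ of minimum size subject to a) and b), and let $\In$ be the inner set. For $u\in N_H(\In)$, the set $B_u$ meets $Z$. So $|N_H(\In)|\le z$ and $|\In|>\frac34|V(H)|$.

We claim that $(Z,V(G'))$ is the only light separation $(X',Y')$ with $Z\subseteq X'$ and order $|Z|$. Any other one has $Y'\ne V(G')$. As in (\ref{eq:link}), we may contract disjoint paths from $Z$ to $X'\cap Y'$ and then restrict to $Y'$. A component of $B_v\cap Y'$ that avoids $X'$ is a component of $B_v$ that avoids $Z$, so it is all of $B_v$. Thus a) and b) persist as above, contradicting minimality.

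An edge within $Z$ could be deleted, so there is none. Suppose that an edge lies within some $B_v$. Contracting it preserves a). A separation violating b) afterwards would lift to one of order $|Z|$ with both ends of the edge in its separator, contrary to the claim. So there is no such edge. Hence inner sets are single vertices, and the other sets lie in $Z$.

Suppose next that an edge $xy$ does not join sets $B_u,B_v$ with $uv\in E(H)$. Deleting it preserves a), so some $(X',Y')$ must then violate b), with $x\in X'\setminus Y'$ and $y\in Y'\setminus X'$. By the claim, $(X',Y'\cup\{x\})=(Z,V(G'))$. So $x\in Z$, and $y$ is its only neighbor. But then $(Z\cup\{y\},V(G')\setminus\{x\})$ has order $|Z|$. It is light because $|\In|-1>|V(H)|/2$, which contradicts the claim.

Finally, by b), no vertex of $Z$ is isolated. By the claim, there is no isolated vertex outside $Z\cup\bigcup_v B_v$. So every vertex lies in some $B_v$, and we define $\phi$ by $x\in B_{\phi(x)}$.
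\end{IEEEproof}

\subsection{Crossbars of nearly linear size}

\begin{theorem}[Crossbar]\label{thm:crossbar}
There is an absolute integer $c$ such that, for every integer $1\le z\le\kappa^3$, some $z$-robust graph $H_z$ of size at most $zL^c$ has the following property. Given a model of $H_z$, let $(X,Y)$ be a tight separation of order at most $z$. Then every graph $J$ on $Z=X\cap Y$ of maximum degree at most $3$ is a minor of $G[Y]$ rooted at $Z$.
\end{theorem}
\begin{IEEEproof}
Put $n=zL^3$ and $q=L^2$. A suitable power of a constant-degree expander on $n$ vertices is $d$-regular, with $d=L^{O(1)}$ and all nontrivial eigenvalues at most $d/L^3$ in absolute value. Discard its loops and call it $E_0$. By the expander mixing lemma, a vertex set $W$ spans at most
\begin{equation}\label{eq:mix}
(|W|/n+L^{-3})\,d|W|/2
\end{equation}
edges, and it has at least $d|W|/3$ leaving edges if $|W|\le n/2$. Let $E_1$ consist of $q$ copies of each edge of $E_0$, and let $H_z$ be the line graph of $E_1$. It has size $zL^{O(1)}$ and at least $ndq/6$ vertices.

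In a separation of $H_z$ of order at most $z$, the two sides minus the separator cover disjoint vertex sets of $E_1$. All edges leaving the smaller of these sets belong to the separator, so that set has at most $3z/(dq)$ vertices. The corresponding side has at most $3z$ elements. In particular, $H_z$ is $z$-robust.

Apply Lemma \ref{lem:normal}. By the last paragraph, at most $3z$ edges of $E_1$ lie outside $\In$. Let $W$ be the set of their ends. As long as some vertex outside $W$ has more than $d/L^2$ edges of $E_0$ into $W$, add it to $W$. After $6z$ additions, we would have $|W|\le12z$ and more than $6zd/L^2$ edges inside $W$, contrary to (\ref{eq:mix}). So the process stops with $|W|\le12z$. The graph $E_0-W$ has edge expansion at least $d/3-d/L^2\ge d/4$.

Let $Q\subseteq\In$ consist of the edges of $E_1$ with an end outside $W$. It contains all but at most $6zdq$ edges. By property 3) and Menger's theorem, $G'$ has $|Z|$ disjoint paths from $Z$ to $Q$. Stop each at its first element of $Q$. The preceding element is an edge inside $W$, or a root $x$ with $\phi(x)$ inside $W$. Therefore the path from $x\in Z$ ends at an edge joining $W$ to some vertex $w_x\notin W$. Each vertex serves as $w_x$ for at most $qd/L^2=d$ roots.

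For each $xy\in E(J)$, place a unit demand between $w_x$ and $w_y$. Each vertex has demand at most $3d$. By Theorem \ref{thm:llr}, the demands have a fractional routing in $E_0-W$ with load $O(L)$. Choose one path for each demand independently from this routing. By the Chernoff bound, an edge lies on more than $q$ paths with probability at most $2^{-q}$. A union bound gives edge-disjoint paths in $E_1-W$.

In $G'$, these paths are vertex-disjoint from each other and from the paths starting in $Z$. Each connects the appropriate two ends, and if $w_x=w_y$, those ends are already adjacent. This gives the rooted model of $J$.
\end{IEEEproof}

Contracting this model shows that $G[X]$, with the edges of $J$ added, is a minor of $G[U]$ rooted at $X$.

\subsection{Tiles in flat clusters}

Put $h=L^{c+7}$. A cluster $U$ is \emph{flat} if $G[U]$ has no $K_{2h}$ minor. An \emph{$a$-tile} is an $a\times a$ grid with $4a$ pendant vertices, called \emph{pins}, one at each end of each row and column.

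\begin{theorem}[Tile]\label{thm:tile}
There is an absolute constant $c'$ with the following property. If $U$ is flat and $W$ is a set of at least $aL^{c'}$ of its port vertices, where $a\ge1$ is an integer, then $G[U]$ has a model of the $a$-tile in which the branch set of every pin meets $W$.
\end{theorem}
\begin{IEEEproof}
Put $n=aL^8$. For large enough $c'$, Lemma \ref{lem:flows} and Theorem \ref{thm:gstw} give a model of the $n\times n$ grid $H$ in $G[U]$. This grid is $z$-robust for $z=\lfloor n/3\rfloor$. Indeed, the rows and columns that miss a set of at most $z$ vertices have a connected union, which omits at most $z^2$ vertices.

Shrink $W$ to $64aL^3\le z/L^4$ vertices. The separation $(W,U)$ is light. Take a tight separation $(X,Y)$ for $W$, with separator $Z$. Lemma \ref{lem:light} gives $|W|\le8|Z|L^3$, so $8a\le|Z|\le|W|\le n/L^4$. Apply Lemma \ref{lem:normal}. By (\ref{eq:link}), it suffices to find a tile in $G'$ whose pins meet $Z$.

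Call a row or column \emph{clean} if it avoids $\phi(Z)$. The union of the clean lines is connected, avoids $N_H(\In)$, and is large enough to meet $\In$. Hence it lies in $\In$. By symmetry, there is a set $Z'$ of $4a$ roots whose images lie in the first $\lceil n/2\rceil$ columns. Choose a clean column $t\in[0.7n,0.8n]$, and let $Q$ consist of its vertices in clean rows. Let $G''$ be induced in $G'$ by $Z'$ and the vertices of $\In$ in the first $t$ columns.

We claim that $G''$ has $4a$ disjoint $Z'$--$Q$ paths. Otherwise, a set $K$ of fewer than $4a$ vertices meets all such paths. Let $O$ be the set reachable from $Z'\setminus K$ in $G''-K$. A clean row that avoids $K$ also avoids $O$, as it leads to $Q$. The same holds for a clean column in $[0.6n,0.65n]$ that avoids $K$, since it meets such a row. Thus $O\cap\In$ lies to the left of that column. It follows that all outer neighbors of $O$ in $G'$ belong to $K\cup(Z\setminus Z')$. The separation $(O\cup K\cup Z,\ V(G')\setminus O)$ has order less than $|Z|$, and its first side misses all clean rows that avoid $K$. This contradicts property 3) and proves the claim.

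The $4a$ rows reached by these paths, together with $2a$ clean columns to the right of $t$, give a $4a\times2a$ grid minor. Each of its rows is joined on the left to its own root. In this grid, place the tile in rows $2a+1,\dots,3a$ and columns $1,\dots,a$. Its left side is already joined to roots. For $1\le j\le a$:
\begin{itemize}
\item extend column $j$ up to row $2a+1-j$ and turn left;
\item extend column $j$ down to row $3a+j$ and turn left;
\item extend row $2a+j$ to column $a+j$, go up to row $a+1-j$, and turn left.
\end{itemize}
These paths are disjoint and supply the other pins.
\end{IEEEproof}

\section{Finding a Crossbar or Many Flat Clusters}\label{sec:recursion}

\subsection{Parameters and invariant}

Fix a scale $s\ge L^{10}$, and define
\begin{align*}
R&=2^{\lceil\sqrt{L\log_2L}\rceil}, & i^*&=\lceil3L/\log_2R\rceil,\\
\Delta_i&=sRL^{26+(c+12)i}, & \mu&=s/(RL^6).
\end{align*}
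The integer $\Lambda=h\Delta_{i^*}/s$ does not depend on $s$. It exceeds every fixed power of $L$, and
\begin{equation}\label{eq:Lambda}
\Lambda=2^{O(\sqrt{L\log L})}.
\end{equation}
A cluster $U$ is \emph{large} if $b(U)\ge s$, and \emph{small} otherwise. A \emph{patch} is a flat cluster with $s\le b(U)\le s\Lambda$.

\begin{definition}[\textbf{Universal cluster}]
A cluster $S$ is $i$-universal if every simple graph of size at most $h+b(S)/\Delta_i$ is a minor of $G[S]$.
\end{definition}

\begin{definition}[\textbf{Rich cluster}]
A cluster $S$ is $i$-rich if it contains at least $b(S)/(h\Delta_i)$ disjoint patches that can simultaneously send $\mu$ units of flow each, within $G[S]$, to the ports of $S$. Each port may receive at most one unit, and each edge may carry at most $iL^3$ units.
\end{definition}

\noindent\textbf{\textit{Invariant at level $i$:}} \emph{Every large cluster with at most $R^i$ vertices is $i$-universal or $i$-rich.}

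\smallskip
For the next two subsections, assume the invariant at level $i-1$, where $1\le i\le i^*$. Let $S$ be a cluster with $|S|\le R^i$ and $b=b(S)>h\Delta_i$. Call the clusters given by Lemma \ref{lem:split} its \emph{children}. A large child that is not $(i-1)$-universal is an \emph{obstacle}. Every obstacle is $(i-1)$-rich. Let $\rho$ be the probability that the random path of $S$ meets an obstacle.

\subsection{Frequent obstacles}

\begin{lemma}\label{lem:rich}
If $\rho>1/80$, then $S$ is $i$-rich.
\end{lemma}
\begin{IEEEproof}
Stop the random path when it first meets an obstacle, discard the outcomes that meet none, and multiply all probabilities by $b/L^5$. This gives a flow of value more than $b/(80L^5)$ from the ports of $S$ to the obstacles. It has load at most one on every edge and port, and it uses no edge inside an obstacle. Let $f_U\le b(U)$ be the amount that reaches the obstacle $U$.

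There are at most $66Rb/s$ obstacles. Those with $f_U<\mu$ receive at most $66b/L^6$ in total, so the others receive at least $b/(160L^5)$.

In each of the latter, keep $\lfloor f_U/\mu\rfloor$ of the patches that witness richness, or all of them if there are fewer. In either case, we keep at least $f_U/(h\Delta_{i-1})$ patches. They send at most $f_U$ units to the ports of $U$. By Lemma \ref{lem:flows}, this flow can be moved to the ports through which $f_U$ arrives, at an additional load of $L^3$. From there, it follows the first flow backwards. The number of patches kept is at least $b/(160L^5h\Delta_{i-1})\ge b/(h\Delta_i)$.
\end{IEEEproof}

\subsection{Rare obstacles}

Suppose that $\rho\le1/80$. Let $H$ be a simple graph of size $m\le h+b/\Delta_i\le2b/\Delta_i$. Replace each vertex $v$ by a path on $\deg(v)+2$ vertices. This shows that $H$ is a minor of a simple graph $H^\circ$ with maximum degree at most $3$, no isolated vertex, and at most $3m$ edges. Subdivide each edge of $H^\circ$ twice to obtain $H'$, with $m'\le9m$ edges. Put
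\[
\lambda=m'L^5/b\le L^6/\Delta_i.
\]

Assign an independent uniform port of $S$ to each vertex of $H'$. For each edge $e$ of $H'$, use a fresh random seed to draw a path $P_e$ between the ports at its ends, according to Lemma \ref{lem:flows}. Each $P_e$ is distributed as the random path of $S$. Paths of pairwise non-adjacent edges are independent.

We turn $P_e$ into a \emph{route} that visits each child at most once. The first visit is to the child that contains the first vertex of $P_e$. This vertex is its \emph{entry}, and the last vertex of $P_e$ in that child is its \emph{exit}. The next vertex of $P_e$ is the entry of the next visit, and so on. Entries and exits are port vertices of their children.

In a large child $U$, fix one port at each port vertex. Using the distributions of Lemma \ref{lem:flows} for $U$, join the entry to a uniform port of $U$, and join that port to the exit. Extract a path from this walk, and regard it as the visit. These choices are part of the seed of $e$. Each vertex is the entry with probability at most $L^5/b$, and likewise for the exit. So each vertex of $U$ lies on the visit with probability at most
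\begin{equation}\label{eq:load}
2\cdot\frac{L^5}{b}\cdot b(U)\cdot\frac{L^5}{b(U)}=\frac{2L^{10}}{b}.
\end{equation}

The \emph{footprint} of a route consists of the small children that it visits, each counted as one element, and the first and last $L^{14}$ vertices of each visit to a large child. For a large child $U$, let $Z_U$ be the set of all entries and exits in $U$, and put $k_U=L^2+\lambda L\,b(U)$. Our parameters give
\begin{equation}\label{eq:kU}
k_U\le\frac{b(U)}{L^7},\qquad k_U\le\frac{h+b(U)/\Delta_{i-1}}{L^{c+5}}.
\end{equation}

\begin{lemma}\label{lem:routes}
The routes can be chosen so that:
\begin{enumerate}
\item no route visits an obstacle;
\item routes of non-adjacent edges have disjoint footprints;
\item $|Z_U|<k_U$ for every large child $U$;
\item for $L^2\le j\le k_U$, no $j$-pocket of a large child $U$ contains $j$ vertices of $Z_U$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
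A route visits a child $U$ with probability at most $L^5b(U)/b$. Hence its footprint has expected size at most $2L^{14}\cdot66RL^5$. By (\ref{eq:load}) and the definition of small children, any fixed element belongs to it with probability at most $sL^5/b$. So two independent footprints meet with probability at most $\sigma=132RsL^{24}/b$, and
\[
m'\sigma=132RsL^{19}\lambda\le132/L\le1/80.
\]

Introduce a bad event for each $P_e$ meeting an obstacle, and one for each non-adjacent pair whose footprints meet. Give each bad event twice its probability as its weight. The events that involve a given edge have total weight at most $1/20$. Each edge is adjacent to at most four others, so the events that share a variable with its route have total weight at most $1/4$. Thus $w(B)\ge1/2$ for every bad event $B$, and Theorem \ref{thm:lll} applies.

Condition on the absence of bad events, which gives 1) and 2). An event determined by $t$ routes becomes at most $2^t$ times more likely. Fix a set $Q$ of port vertices of $U$. If $|Z_U\cap Q|\ge j$, then at least $j/2$ paths $P_e$ meet $Q$. Among their edges, $t=\lceil j/10\rceil$ are pairwise non-adjacent. Whenever $\lambda|Q|/j\le1/L$, this has probability at most
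\begin{equation}\label{eq:tail}
\binom{m'}{t}\left(\frac{2L^5|Q|}{b}\right)^t\le\left(\frac{60}{L}\right)^{j/10}.
\end{equation}

For 3), apply (\ref{eq:tail}) with $j=k_U$ to the set of all port vertices of $U$. For 4), apply it to the port vertices of $U$ in each set from Lemma \ref{lem:pockets}. That lemma applies by (\ref{eq:kU}), and $16\lambda L^3\le1/L$. Summing over the children, the failure probability is at most
\[
\kappa^3\left(\frac{60}{L}\right)^{L^2/10}+\kappa^6L^3\sum_{j\ge L^2}4^{16j}\left(\frac{60}{L}\right)^{j/10},
\]
which is less than $1$ for large $\kappa$.
\end{IEEEproof}

The routes may still intersect deep inside large children. We now remove these intersections with crossbars.

\begin{lemma}\label{lem:universal}
If $\rho\le1/80$, then $S$ is $i$-universal.
\end{lemma}
\begin{IEEEproof}
Fix routes as in Lemma \ref{lem:routes}. Let $U$ be a large child that is visited. It is $(i-1)$-universal, so it has a model of $H_z$ for $z=\lfloor(h+b(U)/\Delta_{i-1})/L^c\rfloor$. By (\ref{eq:kU}), $|Z_U|\le z/L^4$. Take a tight separation $(X,Y)$ of $G[U]$ for $Z_U$. Its separator $Z$ has at most $|Z_U|$ vertices, since $(Z_U,U)$ is light.

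Let $W$ be a component of $G[X]$ with $j=|W\cap Z_U|\ge1$. Then $|W\cap Z|\le j$, since otherwise
\[
\big((X\setminus W)\cup(W\cap Z_U),\ Y\cup W\big)
\]
would be a light separation of smaller order. Hence $e(W,U\setminus W)\le8j$. Lemma \ref{lem:light} gives $p_U(W)\le b(U)/2$, so $W$ is a $j$-pocket. By 3) and 4), $j<L^2$. Therefore $b(W)\le16L^5$, and R3 gives
\begin{equation}\label{eq:smallW}
|W|\le256L^{13}<L^{14}.
\end{equation}

If a visit to $U$ avoids $Z$, it stays in one such component, and we keep it. Otherwise, keep its part up to its first vertex in $Z$ and its part from its last vertex in $Z$. If these two vertices differ, join them by a new edge. By (\ref{eq:smallW}), all vertices kept belong to the footprint. Footprints with a common element belong to pairwise adjacent edges of $H'$, and there are at most three such edges. So the new edges form a graph $J$ on $Z$ of maximum degree at most $3$.

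By Theorem \ref{thm:crossbar}, we may replace $G[U]$ by $G[X]$ together with $J$. Do this for every visited large child, and contract every small child. In the resulting minor of $G[S]$, each edge of $H'$ is represented by a path. Paths of edges with a common end share the corresponding endpoint, and paths of non-adjacent edges are disjoint.

For a vertex $v$ of $H^\circ$, let $B_v$ be the union of the paths of the edges of $H'$ at $v$. These sets are connected and disjoint. For an edge $uv$ of $H^\circ$, the path of its middle third joins $B_u$ to $B_v$. It avoids every other $B_w$ and every other middle path. Thus $H^\circ$, and hence $H$, is a minor of $G[S]$.
\end{IEEEproof}

\subsection{The dichotomy}

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
For every $s$ with $L^{10}\le s\le\kappa$, at least one of the following holds.
\begin{enumerate}
\item[$A_s$)] Every simple graph of size at most $\kappa/(s\Lambda)$ is a minor of $G$.
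\item[$B_s$)] There are at least $\kappa/(s\Lambda)$ disjoint patches such that every set $X$ containing $r$ of them has $b(X)\ge rs/\Lambda$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
We prove the invariant by induction on $i\le i^*$. At level $0$, there are no large clusters. At level $i\ge1$, consider a large cluster $S$. Suppose that $b(S)\le h\Delta_i$. If $G[S]$ has a $K_{2h}$ minor, then $S$ is $i$-universal. If not, $S$ is itself a patch, and it is $i$-rich because $\mu\le b(S)$. When $b(S)>h\Delta_i$, apply Lemma \ref{lem:rich} or Lemma \ref{lem:universal}.

The cluster $V$ has $\kappa$ ports and at most $R^{i^*}$ vertices. If it is $i^*$-universal, then $A_s$ holds. If it is $i^*$-rich, then $r\mu$ units leave any set $X$ that contains $r$ of its patches. Hence $b(X)\ge r\mu/(i^*L^3)\ge rs/\Lambda$, and $B_s$ holds.
\end{IEEEproof}

\section{Grid Construction}\label{sec:grid}

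\begin{lemma}\label{lem:grid}
If $\kappa\ge g^2\Lambda^{14}$, then $G$ has a $g\times g$ grid minor.
\end{lemma}
\begin{IEEEproof}
Consider the scales $\Lambda^3,2\Lambda^3,4\Lambda^3,\dots$, up to the first that is at least $g\Lambda$. If $A_s$ holds at the first scale, we are done, because the grid has size at most $3g^2$. If $B_s$ holds at the last scale, some patch has at least $g\Lambda/9$ port vertices, and Theorem \ref{thm:tile} gives the grid. Otherwise, there is a scale $s$ with $\Lambda^3\le s<g\Lambda$ for which both $B_s$ and $A_{2s}$ hold. Put
\[
z=\left\lfloor\frac{\kappa}{s\Lambda^2}\right\rfloor,\quad
r=\left\lfloor\frac{\kappa}{s^2\Lambda^4}\right\rfloor,\quad
a=\left\lfloor\frac{s}{\Lambda^3}\right\rfloor .
\]
All three are positive. By $A_{2s}$, the graph $G$ has a model of $H_z$. Choose $r$ of the patches from $B_s$. Let $W$ be their union, and let $W_0$ be the set of their port vertices. Then $|W_0|\le rs\Lambda\le z/L^4$.

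The separation $(W,(V\setminus W)\cup W_0)$ has order $|W_0|$. Since $b(W\setminus W_0)\le8|W_0|<z/4$, Lemma \ref{lem:light} shows that its reverse is not light. So it is light. Take a tight separation $(X,Y)$ for $W$, with separator $Z$. Then $|Z|\le z/L^4$. By $B_s$ and Lemma \ref{lem:light},
\[
rs/\Lambda\le b(X)\le8|Z|+8|Z|L^3,
\]
so $|Z|\ge2rs/\Lambda^2$.

By (\ref{eq:link}), $G[X]$ has $|Z|$ disjoint paths from $W$ to $Z$. We may assume that each meets $W$ only in its first vertex. This vertex is a port vertex of its patch. For a one-vertex path, the reason is that tightness gives every vertex of $Z$ a neighbor in $Y\setminus X$. Thus at most $s\Lambda$ paths start in any patch. It follows that at least $r/\Lambda^3$ patches contain at least $s/\Lambda^2\ge aL^{c'}$ starting vertices each.

Theorem \ref{thm:tile} gives an $a$-tile in each of these patches. The paths extend all pins disjointly to $Z$. Since $s/(2\Lambda^3)\le a\le g$, the number of tiles is at least
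\[
\frac{r}{\Lambda^3}\ge\frac{\kappa}{2s^2\Lambda^7}\ge\frac{16g^2\Lambda^6}{s^2}\ge\left\lceil\frac ga\right\rceil^2 .
\]
Arrange $\lceil g/a\rceil^2$ tiles in a square array. Let $J$ be the matching on $Z$ that pairs corresponding pins on the facing sides of neighboring tiles. By Theorem \ref{thm:crossbar}, $G[X]$ together with $J$ is a minor of $G$. It has a grid minor of side $a\lceil g/a\rceil\ge g$.
\end{IEEEproof}

\begin{theorem}[Excluded Grid Theorem]\label{thm:main}
Every graph of sufficiently large treewidth $k$ has a grid minor of side at least $\sqrt k\,2^{-O(\sqrt{\log k\log\log k})}$. Consequently, (\ref{eq:main}) holds and $f(g)=g^{2+o(1)}$.
\end{theorem}
\begin{IEEEproof}
Pass to a reduced network by Theorem \ref{thm:reduce}. Apply Lemma \ref{lem:grid} with $g=\lfloor\sqrt\kappa/\Lambda^7\rfloor$, and use (\ref{eq:Lambda}). Solving for $k$ gives (\ref{eq:main}). The matching lower bound on the exponent is from \cite{rst}.
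\end{IEEEproof}

The dichotomy also bounds the treewidth when a second graph is excluded.

\begin{corollary}[Two Excluded Minors]
Let $H$ be a simple graph of size $m$. A graph with no $H$ minor and no $g\times g$ grid minor has treewidth at most $(mg)^{1+o(1)}$.
\end{corollary}
\begin{IEEEproof}
Pass to a reduced network, and suppose that $\kappa\ge mg\Lambda^2$. Apply Theorem \ref{thm:dichotomy} with $s=g\Lambda$. Then $A_s$ gives $H$, while $B_s$ gives the grid by Theorem \ref{thm:tile}. So $\kappa<mg\Lambda^2$, and (\ref{eq:Lambda}) completes the proof.
\end{IEEEproof}

\section{Conclusions}\label{sec:conclusions}

We showed that the treewidth needed to force a $g\times g$ grid minor is $g^{2+o(1)}$. The system matrix gave a minor in which small cuts hide only small sets. In that minor, flat clusters are the only obstacle to routing many disjoint paths. When they limit the number of paths, they contain enough grid area to make up for the loss.

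The factor $2^{O(\sqrt{\log g\log\log g})}$ arises because each level of the recursion loses a power of $\log\kappa$. Whether it can be made polylogarithmic, and whether $f(g)=\Theta(g^2\log g)$ as suggested in \cite{rst}, are not resolved here.

\end{document}
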